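\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\diver}{\operatorname{div}}

\begin{document}

\title{Sharp heat concentration and exponential inequalities for minimal submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Sigma^n$ be a minimal submanifold of a Cartan--Hadamard manifold with
sectional curvature at most $-k^2$. The dimension and codimension are
arbitrary. We prove that its heat kernel satisfies
\[
 \int_E p_t(x,y)\,dx\leq\int_{E^*}h_t
\]
for every set $E\subset\Sigma$ of finite volume. Here $h_t$ is the heat
kernel of the $n$-dimensional model space, and $E^*$ is the centered ball
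with the volume of $E$. This gives Adams's inequality of every real order,
with the Euclidean exponent. For $n\geq3$, we also prove Moser's inequality
with the sharp exponent on every immersed submanifold. An arbitrarily small
mean curvature term in the energy suffices.

The usual proofs need the sharp isoperimetric inequality, which is not known
in this setting. We use pointwise kernel bounds to confine level sets to
ambient balls. A radial vector field then bounds their perimeter. This bound
is sharp at the one level where the maximum principle needs it.
\end{abstract}

\section{Introduction}

A pointwise heat kernel bound limits the temperature at each point. A
concentration bound limits the heat that a set of given volume can hold. We
prove the sharp concentration bound for every minimal submanifold of a
Cartan--Hadamard manifold. We also prove the sharp exponential inequalities
of Moser and Adams on these submanifolds.

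Cheng, Li and Yau \cite{CLY} proved the pointwise comparison for minimal
submanifolds of space forms. Markvorsen \cite{Mar} treated upper curvature
bounds. One cannot obtain the concentration bound by integrating these
estimates. Many sheets may cross one ambient ball, so its intersection with
the submanifold has no upper volume bound.

The standard method is symmetrization \cite{Ban,Tal}. It requires the sharp
isoperimetric inequality. For minimal submanifolds of Euclidean space,
Brendle \cite{Bre} proved that inequality in codimension at most two. Han
and Xu \cite{HX} reached codimension four. Li, Wu and Zhou \cite{LWZ}
treated surfaces in every codimension. Impera, Rimoldi and Veronelli
\cite{IRV} obtained the Euclidean constant in hyperbolic space, in
codimension at most four. The comparison in a Cartan--Hadamard manifold
itself is proved in \cite{OA}. For its minimal submanifolds, the sharp
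isoperimetric inequality is open in general. We do not prove it here.
Theorem~\ref{thm:heat} gives the heat kernel comparison without it.

\medskip

The same obstacle appears for the inequalities of Moser \cite{Mos} and Adams
\cite{Ada}. Bertrand and Sandeep \cite{BS} proved Adams inequalities on
Cartan--Hadamard manifolds with pinched curvature. Do, Lam, Lu and Ponciano
\cite{DLLP} obtained a Moser--Trudinger inequality by symmetrization on
submanifolds of nonnegatively curved spaces. The closest work is that of
Chen and Ma \cite{CM}. They prove critical exponential inequalities, with a
mean curvature potential, for surfaces of any codimension in
Cartan--Hadamard manifolds. To our knowledge, the sharp exponents in
arbitrary dimension and codimension were not known, even in Euclidean space.
Theorems~\ref{thm:adams} and~\ref{thm:moser} establish them.

\medskip

The proof compares the heat flow with the model flow, level by level.
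Suppose that the comparison fails. Then there is a contact level at which
the two superlevel sets have the same volume. The pointwise bound puts the
set in $\Sigma$ inside an ambient ball with the radius of the model set.
The linear isoperimetric inequality in this ball is now exactly the sharp
inequality. No other level is needed.

Moser's inequality involves a gradient, so it needs one more argument. For
sets $E\subset F$, we construct a vector field with unit source on $E$. Its
critical norm on $F$ has the Euclidean logarithmic bound, up to an additive
constant. We obtain it by averaging gradients of Green functions. This
construction allows nonzero mean curvature.

In Section~\ref{sec:main} we state the theorems and reduce them to two
propositions. Section~\ref{sec:heat} compares the heat flows.
Section~\ref{sec:field} constructs the vector field.

\section{The main theorems}\label{sec:main}

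Let $M$ be a complete simply connected Riemannian manifold with sectional
curvature at most $-k^2$, where $k\geq0$. Let $\Sigma$ be a smooth
$n$-manifold without boundary, $n\geq2$, immersed in $M$. It need not be
complete, connected or orientable. We write $H$ for the trace of its second
fundamental form and $|E|$ for volume in $\Sigma$. Once $y\in\Sigma$ is
fixed, $r$ denotes the distance in $M$ from the image of $y$.

Let $\omega_n$ be the volume of the unit ball in $\R^n$. Set
\[
 S(s)=\frac{\sinh ks}{k},\qquad A(s)=n\omega_nS(s)^{n-1},\qquad
 V(s)=\int_0^sA,
\]
with $S(s)=s$ if $k=0$. Let $h_t(s)$ be the heat kernel of the
$n$-dimensional simply connected space of curvature $-k^2$, at distance $s$.
Let $p_t$ be the minimal heat kernel of $\partial_t-\Delta$ on $\Sigma$. It
is the increasing limit of the Dirichlet kernels $p_t^D$ of smooth compact
domains $D$.

\begin{theorem}\label{thm:heat}
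Assume that $H=0$. Let $y\in\Sigma$ and $t>0$. If $E\subset\Sigma$ is
measurable and $|E|=V(R)$, then
\begin{equation}\label{eq:main}
 \int_Ep_t(x,y)\,dx\leq\int_0^Rh_t(s)A(s)\,ds.
\end{equation}
\end{theorem}

Equality holds for centered balls in the model space. For $0<\alpha<n$,
define the fractional integral $I_\alpha f(x)=\int K_\alpha(x,y)f(y)\,dy$ by
\[
 K_\alpha(x,y)=\frac1{\Gamma(\alpha/2)}\int_0^\infty
 t^{\alpha/2-1}p_t(x,y)\,dt.
\]
Set
\[
 p=\frac n\alpha,\qquad q=\frac n{n-\alpha},\qquad
 \beta=\frac1{\omega_n}\left(
 \frac{2^\alpha\pi^{n/2}\Gamma(\alpha/2)}{\Gamma((n-\alpha)/2)}\right)^q.
\]

\begin{theorem}\label{thm:adams}
Assume that $H=0$. Let $\Omega\subset\Sigma$ have finite volume. If $f$
vanishes outside $\Omega$ and $\|f\|_p\leq1$, then
\[
 \int_\Omega\exp\bigl(\beta|I_\alpha f|^q\bigr)\leq C(n,\alpha)|\Omega|.
\]
If $\alpha=2j$ is an even integer and $\Omega$ is open, the same bound holds
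with $u$ in place of $I_\alpha f$, for every $u\in C_c^\infty(\Omega)$ with
$\|\Delta^ju\|_p\leq1$.
\end{theorem}

The exponent $\beta$ is optimal already in $\R^n$ \cite{Ada}. Taking
$\Sigma=\Omega$ gives the inequality for all powers of order less than $n$ of
the Dirichlet Laplacian. The case $n=2$, $\alpha=1$ is Moser's inequality on
minimal surfaces.

The next theorem does not assume minimality. Set $n'=n/(n-1)$ and
$\alpha_n=n(n\omega_n)^{1/(n-1)}$. For $\varepsilon>0$, write
\[
 \cE(u)=\int_\Sigma\bigl(|\nabla u|^n+\varepsilon|H|^n|u|^n\bigr).
\]

\begin{theorem}\label{thm:moser}
Let $n\geq3$ and $\varepsilon>0$. Let $u$ be a compactly supported Lipschitz
function on $\Sigma$ with $\cE(u)\leq1$. Then
\[
 \int_{\{u\neq0\}}\exp\bigl(\alpha_n|u|^{n'}\bigr)
 \leq C(n,\varepsilon)\,|\{u\neq0\}|.
\]
\end{theorem}

Moser's concentrating functions show that $\alpha_n$ cannot be increased on
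any $\Sigma$. Constants on a round sphere show that $\varepsilon=0$ is not
allowed in general.

\bigskip

We begin with the heat kernel. For $a\geq0$, set
\[
 \cF(a,t)=\int_0^\infty(h_t(s)-a)_+A(s)\,ds.
\]
Let $D\subset\Sigma$ be a smooth compact domain and let $\tau>0$. Consider
data $f\in C_c^\infty(\operatorname{int}D)$ with
\begin{equation}\label{eq:data}
 0\leq f\leq h_\tau(r),\qquad
 \int_D(f-a)_+\leq\cF(a,\tau)\quad\text{for all }a\geq0.
\end{equation}
When $H=0$, Proposition~\ref{prop:heat} shows that the Dirichlet heat flow
$u$ of $f$ satisfies
\begin{equation}\label{eq:flow}
 \int_D(u(\cdot,t)-a)_+\leq\cF(a,t+\tau)
 \qquad(a\geq0,\ t\geq0).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:heat} from \eqref{eq:flow}]
Choose $D$ with $y$ in its interior, and fix $0<\vartheta<1$. Near $y$, the
ratio of $r$ to the intrinsic distance tends to one. Hence $y$ has an
embedded neighborhood $U\Subset\operatorname{int}D$ with
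\[
 \vartheta\,|U\cap\{r<s\}|\leq V(s)\qquad\text{for all }s>0.
\]
Take $\chi\in C_c^\infty(U)$ with $0\leq\chi\leq1$ and $\chi=1$ near $y$.
Set $f=\vartheta\chi h_\tau(r)$. Then
$(f-a)_+\leq\vartheta1_U(h_\tau(r)-a)_+$. Since $h_\tau$ is decreasing, the
layer cake formula gives \eqref{eq:data}.

As $\tau\downarrow0$, the measures $f\,dx$ converge to $\vartheta\delta_y$.
Thus $u(x,t)\to\vartheta p^D_t(x,y)$. Apply Fatou's lemma in
\eqref{eq:flow}. Then let $\vartheta\uparrow1$ and exhaust $\Sigma$. We obtain
\begin{equation}\label{eq:convex}
 \int_\Sigma(p_t(x,y)-a)_+\,dx\leq\cF(a,t).
\end{equation}
With $a=h_t(R)$, this gives
\[
 \int_Ep_t(x,y)\,dx\leq aV(R)+\cF(a,t)=\int_0^Rh_tA.\qedhere
\]
\end{proof}

Integrating \eqref{eq:convex} in $a$ shows that every $L^m$ norm of
$p_t(\cdot,y)$, $1\leq m\leq\infty$, is at most that of the model kernel.

\begin{proof}[Proof of Theorem~\ref{thm:adams}]
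We follow Adams \cite{Ada}. We first check that the concentration bound is
enough for O'Neil's inequality \cite{ON}.

Apply Theorem~\ref{thm:heat} with $k=0$. Multiply by
$t^{\alpha/2-1}/\Gamma(\alpha/2)$ and integrate in $t$. The right side becomes
the integral of the Euclidean Riesz kernel over a ball. Thus
\begin{equation}\label{eq:riesz}
 \int_EK_\alpha(x,y)\,dx\leq\int_0^{|E|}\kappa(v)\,dv
 =p\,|E|\,\kappa(|E|),\qquad \kappa(v)=(\beta v)^{-1/q}.
\end{equation}
We may assume that $f\geq0$. Fix $E\subset\Omega$ with $|E|=s>0$, and set
$g(y)=s^{-1}\int_EK_\alpha(x,y)\,dx$. By \eqref{eq:riesz}, we have
$g\leq p\kappa(s)$. By \eqref{eq:riesz} and the symmetry of $K_\alpha$, we
also have $\int_Fg\leq\int_0^{|F|}\kappa$ for every $F$.

Let $g_0=p\kappa(s)$ on $(0,s)$ and $g_0=\kappa$ on $[s,\infty)$. The two
bounds give $\int_Fg\leq\int_0^{|F|}g_0$. Apply this to the superlevel sets of
$f$ and integrate. We get
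\[
 \frac1s\int_EI_\alpha f=\int fg\leq\int_0^{|\Omega|}f^*g_0,
\]
where $f^*$ is the decreasing rearrangement. Hence the rearrangement $w^*$ of
$I_\alpha f|_\Omega$ satisfies
\[
 \beta^{1/q}w^*(s)\leq p\,s^{-1/q}\int_0^sf^*(v)\,dv
 +\int_s^{|\Omega|}v^{-1/q}f^*(v)\,dv.
\]
Put $s=|\Omega|e^{-t}$, $v=|\Omega|e^{-\sigma}$ and
$\phi(\sigma)=v^{1/p}f^*(v)$. Then $\int_0^\infty\phi^p\leq1$, and the right
side equals $\int_0^\infty a(\sigma,t)\phi(\sigma)\,d\sigma$. Here $a=1$ for
$\sigma<t$ and $a=pe^{(t-\sigma)/q}$ for $\sigma>t$.

We use \cite[Lemma~1]{Ada} in the following form. Let $a,\phi\geq0$. Suppose
that $a\leq1$ for $0<\sigma<t$, that $\int_t^\infty a^q\,d\sigma\leq b^q$ for
all $t$, and that $\int_0^\infty\phi^p\leq1$. Then
\[
 \int_0^\infty\exp\Bigl[\Bigl(\int_0^\infty a\phi\,d\sigma\Bigr)^q-t\Bigr]dt
 \leq C(p,b).
\]
Our kernel has $b=p$. This proves the first assertion.

For the second, let $P_t$ be the semigroup of $p_t$. Taylor's formula gives
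\[
 u=\sum_{i<j}\frac{T^i}{i!}P_T(-\Delta)^iu
 +\frac1{(j-1)!}\int_0^Tt^{j-1}P_t(-\Delta)^ju\,dt.
\]
We have $p_T\leq(4\pi T)^{-n/2}$ and $j<n/2$. So the sum tends to zero as
$T\to\infty$. Therefore $u=I_{2j}(-\Delta)^ju$.
\end{proof}

\bigskip

Now let $n\geq3$, with $H$ arbitrary. Let $D$ be a smooth compact domain. Let
$E\subset F\subset\operatorname{int}D$ satisfy $|E|=1$ and $|F|\leq e^T$.
Proposition~\ref{prop:field} gives a vector field $Y$ and a function $z$ with
\begin{equation}\label{eq:field}
 \begin{gathered}
 \int_Ew=\int_D\bigl(Y\cdot\nabla w+\varepsilon^{1/n}|H|\,zw\bigr),\\
 \int_F\bigl(|Y|^{n'}+|z|^{n'}\bigr)\leq\frac{T+C_0}{\alpha_n}.
 \end{gathered}
\end{equation}
The identity holds for every Lipschitz $w$ that vanishes on $\partial D$. The
constant $C_0>0$ depends only on $n$ and $\varepsilon$.

\begin{proof}[Proof of Theorem~\ref{thm:moser} from \eqref{eq:field}]
Let $w\geq0$ be Lipschitz with compact support. Suppose that $w\geq m>0$ on a
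set $E$ of positive volume, and that $|\{w>0\}|\leq e^T|E|$. The energy $\cE$
is unchanged when we scale the metric of $M$. So we may take $|E|=1$. Apply
\eqref{eq:field} with $F=\{w>0\}$. H\"older's inequality gives
\begin{equation}\label{eq:capacity}
 \alpha_n^{1/n'}m\leq\cE(w)^{1/n}(T+C_0)^{1/n'}.
\end{equation}

The rest adapts the proof of \cite[Lemma~1]{Ada}. We may assume that
$u\geq0$. Set $\Omega=\{u>0\}$ and
$\phi(t)=\alpha_n^{1/n'}u^*(|\Omega|e^{-t})$. Fix $0\leq t_1<t_2$, and put
$a_i=u^*(|\Omega|e^{-t_i})$. Then
\[
 |\{u>a_i\}|\leq|\Omega|e^{-t_i}\leq|\{u\geq a_i\}|.
\]
The energies $e_1=\cE(\min(u,a_1))$ and $e_2=\cE((u-a_1)_+)$ satisfy
$e_1+e_2\leq1$. Write $\tau=t_1+C_0$ and $d=t_2-t_1+C_0$. By
\eqref{eq:capacity},
\begin{equation}\label{eq:two}
 \phi(t_1)\leq e_1^{1/n}\tau^{1/n'},\qquad
 \phi(t_2)-\phi(t_1)\leq e_2^{1/n}d^{1/n'}.
\end{equation}
In particular, $\phi(t)^{n'}\leq t+C_0$ for all $t$. For $\Lambda\geq0$, set
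\[
 J_\Lambda=\{t\geq0:t+C_0-\phi(t)^{n'}\leq\Lambda\}.
\]
Then
\[
 \frac1{|\Omega|}\int_\Omega e^{\alpha_nu^{n'}}
 =\int_0^\infty e^{\phi^{n'}-t}\,dt
 =e^{C_0}\int_0^\infty|J_\Lambda|e^{-\Lambda}\,d\Lambda.
\]
It is enough to prove $|J_\Lambda|\leq C(1+\Lambda)$.

Let $t_1<t_2$ belong to $J_\Lambda$, with $t_1>4^{n-1}n\Lambda$. The first
inequality in \eqref{eq:two} gives $e_1\geq(1-\Lambda/\tau)^{n-1}$. Hence
$e_2\leq n\Lambda/\tau\leq4^{1-n}$. For $a,b\geq0$ we have
$(a+b)^{n'}\leq a^{n'}+2a^{n'-1}b+2b^{n'}$. So \eqref{eq:two} gives
\[
 \tau+d-C_0-\Lambda\leq\phi(t_2)^{n'}
 \leq\tau+2(n\Lambda)^{1/n}d^{1/n'}+\frac d2.
\]
Young's inequality yields $d\leq C(1+\Lambda)$. Thus $J_\Lambda$ lies in the
union of $[0,4^{n-1}n\Lambda]$ and an interval of length $C(1+\Lambda)$.
\end{proof}

\section{Comparison of the heat flows}\label{sec:heat}

This section proves the following statement.

\begin{proposition}\label{prop:heat}
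Assume that $H=0$ and that $f$ satisfies \eqref{eq:data}. Then its Dirichlet
heat flow on $D$ satisfies \eqref{eq:flow}.
\end{proposition}

\subsection{Two radial estimates}

We write $\bar\nabla$ for the gradient in $M$. Hessian comparison gives
$\bar\nabla^2r\geq(S'/S)(g_M-dr\otimes dr)$. Hence, for $\psi\geq0$ and any
immersed $\Sigma$,
\begin{equation}\label{eq:radial}
 \diver_\Sigma\bigl(\psi(r)\bar\nabla r\bigr)
 \geq\psi'+(n-1)\frac{S'}S\psi
 +\Bigl(\frac{S'}S\psi-\psi'\Bigr)\bigl(1-|\nabla r|^2\bigr).
\end{equation}
The left side is the trace of the ambient derivative over $T\Sigma$. For an
ambient function $\Phi$, we have
\begin{equation}\label{eq:laplace}
 \Delta\Phi=\diver_\Sigma\bar\nabla\Phi+H\cdot\bar\nabla\Phi.
\end{equation}

Both lemmas below are classical. See \cite{CLY,Mar} for the first and
\cite{CG,Pal} for the second. We include the short proofs. In the rest of this
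section, $H=0$.

\begin{lemma}\label{lem:pointwise}
If $f\leq h_\tau(r)$, then $u(\cdot,t)\leq h_{t+\tau}(r)$ for all $t\geq0$.
\end{lemma}

\begin{proof}
The model kernels in dimensions $n$ and $n+2$ satisfy
\[
 -\frac{h_t'}{S}=2\pi e^{nk^2t}\,h_t^{(n+2)};
\]
see \cite{GN}. Thus $h_t'<0$ away from zero, in every dimension. It follows
that $-h_t'/S$ is decreasing. So the last term in \eqref{eq:radial} is
nonnegative for $\psi=-h_t'$. By \eqref{eq:laplace}, the smooth function
$h_{t+\tau}(r)$ is a positive supersolution of the heat equation on $\Sigma$.
The maximum principle gives the claim.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $B\subset\Sigma$ be a smooth compact domain on which $r\leq b$. Then
\[
 |\partial B|\geq\frac{A(b)}{V(b)}\,|B|.
\]
\end{lemma}

\begin{proof}
Take $\psi=V/A$. The field $\psi(r)\bar\nabla r$ is smooth, and
$\psi'+(n-1)\psi S'/S=1$. Since $S'$ is nondecreasing,
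\[
 nVS'\geq n\int_0^rAS'=AS.
\]
Thus $\psi S'/S-\psi'=n\psi S'/S-1\geq0$. By \eqref{eq:radial}, the field has
tangential divergence at least one. Since $S/S'$ is increasing,
\[
 (n-1)V=\int_0^rA'\frac S{S'}\leq A\frac S{S'}.
\]
Thus $\psi'\geq0$, and the field has length at most $\psi(b)$ on $B$. Apply
the divergence theorem.
\end{proof}

\subsection{The contact level}

\begin{proof}[Proof of Proposition~\ref{prop:heat}]
Set $F(a,t)=\int_D(u(\cdot,t)-a)_+$. Suppose that \eqref{eq:flow} fails. Then,
for some $\eta>0$ and $T>0$, the continuous function
\[
 F(a,t)-\cF(a,t+\tau)-\eta t
\]
has a positive maximum on $[0,\infty)\times[0,T]$. The maximum is attained,
because $F=0$ for large $a$. Let $(a_0,t_0)$ be a maximum point.

By \eqref{eq:data}, we have $t_0>0$. Also
$F(0,t)\leq\int f\leq1=\cF(0,t+\tau)$, so $a_0>0$. Write $h=h_{t_0+\tau}$ and
$u=u(\cdot,t_0)$. Since $F(a_0,t_0)>0$, Lemma~\ref{lem:pointwise} gives
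$a_0<h(0)$. Hence $a_0=h(b)$ for some $b>0$. The function $\cF$ is smooth near
$(a_0,t_0+\tau)$. At this point,
\begin{equation}\label{eq:model}
 \partial_a\cF=-V(b),\qquad
 \partial_a^2\cF=\frac{A(b)}{|h'(b)|},\qquad
 \partial_t\cF=-A(b)|h'(b)|.
\end{equation}

Set
\[
 \mu(a)=|\{u>a\}|,\qquad \varphi(a)=-\int_{\{u>a\}}\Delta u.
\]
Both functions are right continuous. The function $F(\cdot,t_0)$ is convex.
Its one-sided derivatives are $-|\{u\geq a\}|$ and $-\mu(a)$. A smooth
function touches it from above at $a_0$, so these derivatives agree there.
Therefore
\begin{equation}\label{eq:contact}
 |\{u=a_0\}|=0,\qquad \mu(a_0)=V(b).
\end{equation}
The second-order terms give
\[
 \int_0^\delta\bigl(\mu(a_0)-\mu(a_0+s)\bigr)\,ds
 \leq\frac{\delta^2}2\frac{A(b)}{|h'(b)|}+o(\delta^2).
\]
It follows that
\begin{equation}\label{eq:thickness}
 \liminf_{\delta\downarrow0}\frac{\mu(a_0)-\mu(a_0+\delta)}\delta
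 \leq\frac{A(b)}{|h'(b)|}.
\end{equation}
By \eqref{eq:contact} and dominated convergence,
$\partial_tF(a_0,t_0)=-\varphi(a_0)$. Maximality in time and \eqref{eq:model}
now give
\begin{equation}\label{eq:time}
 \varphi(a_0)\leq A(b)|h'(b)|-\eta.
\end{equation}

We show the opposite inequality. Let $a>a_0$ be a regular value of $u$. Then
$\{u\geq a\}$ is a smooth compact domain in the interior of $D$. By
Lemma~\ref{lem:pointwise}, it lies in $\{r\leq b\}$. Lemma~\ref{lem:linear}
bounds its perimeter below by $\mu(a)A(b)/V(b)$. Also
$\varphi(a)=\int_{\{u=a\}}|\nabla u|$.

Let $N_\delta=\{a_0<u\leq a_0+\delta\}$. Sard's theorem, the coarea formula
and \eqref{eq:contact} give
\[
 \int_{N_\delta}|\nabla u|\geq\delta A(b)+o(\delta),\qquad
 \int_{N_\delta}|\nabla u|^2=\delta\varphi(a_0)+o(\delta).
\]
Apply the Cauchy--Schwarz inequality on $N_\delta$ and use
\eqref{eq:thickness}. We obtain
\[
 A(b)^2\leq\varphi(a_0)\frac{A(b)}{|h'(b)|}.
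\]
This contradicts \eqref{eq:time}.
\end{proof}

\section{Construction of the vector field \texorpdfstring{$Y$}{Y}}\label{sec:field}

It remains to construct the pair used in Theorem~\ref{thm:moser}. In this
section, $n\geq3$, $k=0$, and $H$ is arbitrary. Constants $C$ depend only on
$n$ and $\varepsilon$.

\begin{proposition}\label{prop:field}
Let $D$ be a smooth compact domain. Let
$E\subset F\subset\operatorname{int}D$ satisfy $|E|=1$ and $|F|\leq e^T$. Then
there is a pair $(Y,z)$ satisfying \eqref{eq:field}.
\end{proposition}

\subsection{Averaging the Green functions}

Set
\[
 \theta=\frac n{n-2},\qquad \lambda=\frac{n-2}{4n},\qquad
 L=-\Delta+\lambda|H|^2.
\]
Hoffman and Spruck \cite{HS} prove that
$\|f\|_{n'}\leq C(n)\int(|\nabla f|+|H||f|)$ for compactly supported $f$ on
$\Sigma$. We do not need the sharp constant. Applying this to
$|f|^{2(n-1)/(n-2)}$ gives
\begin{equation}\label{eq:sobolev}
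 \|f\|_{2\theta}^2\leq C\int_D\bigl(|\nabla f|^2+\lambda|H|^2f^2\bigr)
 \qquad(f\in H_0^1(D)).
\end{equation}
Thus $L$ is coercive, also on components of $D$ without boundary. Let
$G_y\geq0$ be its Dirichlet Green function with pole $y$. For Lipschitz $w$
vanishing on $\partial D$,
\begin{equation}\label{eq:green}
 w(y)=\int_D\bigl(\nabla G_y\cdot\nabla w+\lambda|H|^2G_yw\bigr).
\end{equation}

For a function $g$, define the pair
\[
 X[g]=\bigl(\nabla g,\ \lambda\varepsilon^{-1/n}|H|g\bigr).
\]
We measure pairs by the norm $|(Y,z)|=(|Y|^{n'}+|z|^{n'})^{1/n'}$. Set
\[
 U=\int_EG_y\,dy,\qquad (Y,z)=X[U].
\]
Integrating \eqref{eq:green} over $E$ gives the identity in \eqref{eq:field}.

The field $X[G_y]$ is not in $L^{n'}$ near its pole. We therefore split it:
\[
 X_y'=X[\min(G_y,1)],\qquad X_y''=X[(G_y-1)_+].
\]
Subsection~\ref{sec:estimates} proves that, uniformly in $y$,
\begin{equation}\label{eq:split}
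 \int_F|X_y'|^{n'}\leq\frac T{\alpha_n}+C,\qquad
 \|X_y'\|_2\leq C,\qquad \|X_y''\|_1\leq C.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:field} from \eqref{eq:split}]
Let $X'$ and $X''$ be the integrals of $X_y'$ and $X_y''$ over $y\in E$. Since
$|E|=1$, they satisfy the same three bounds by convexity.

The function $U\in H_0^1(D)$ solves $LU=1_E$. Hence
\[
 \int_D\bigl(|\nabla U|^2+\lambda|H|^2U^2\bigr)=\int_EU\leq\|U\|_{2\theta}.
\]
By \eqref{eq:sobolev}, we get $\|X[U]\|_2\leq C$. Since $X[U]=X'+X''$, this
also gives $\|X''\|_2\leq C$. For $1<n'\leq2$, we have
\[
 |X'+X''|^{n'}\leq|X'|^{n'}+2\bigl(1+|X'|+|X''|\bigr)|X''|.
\]
The last term has integral at most $C$. This proves the bound in
\eqref{eq:field}.
\end{proof}

\subsection{Estimates for one Green function}\label{sec:estimates}

Fix $y$. Write $G=G_y$ and $\mu(s)=|\{G>s\}|$. Set
$c_n=((n-2)n\omega_n)^{-1}$.

\begin{lemma}\label{lem:green}
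We have $G\leq c_nr^{2-n}$ and $\lambda\int_D|H|^2G\leq1$. For every $s>0$,
\begin{equation}\label{eq:energy}
 \int_{\{G<s\}}|\nabla G|^2+\lambda\int_D|H|^2G\min(G,s)=s,\qquad
 \mu(s)\leq Cs^{-\theta}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\sigma=(1-|\nabla r|^2)^{1/2}$. Use \eqref{eq:radial} with
$\psi=r^{1-n}$, and then \eqref{eq:laplace}. Where $r>0$, we get
\[
 -\Delta r^{2-n}\geq(n-2)r^{-n}\bigl(n\sigma^2-r|H|\sigma\bigr)
 \geq-\lambda|H|^2r^{2-n}.
\]
Thus $Lr^{2-n}\geq0$. At $y$, the ratio $G/(c_nr^{2-n})$ tends to one. The
function $r$ has finitely many other zeros in $D$, and $G$ is bounded near
them. The maximum principle gives $G\leq(1+\delta)c_nr^{2-n}$ for every
$\delta>0$.

Take $w=\min(G,s)$ in \eqref{eq:green}. This gives the identity in
\eqref{eq:energy}. Dividing it by $s$ and letting $s\downarrow0$ gives
$\lambda\int|H|^2G\leq1$. Finally, \eqref{eq:sobolev} applied to $\min(G,s)$
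gives $s^2\mu(s)^{1/\theta}\leq Cs$.
\end{proof}

Set $s_0=e^{-T/\theta}\leq1$ and $g=\min(G,1)$. Define
\[
 Q=\int_{\{s_0<G<1\}}\frac{|\nabla G|^2}G,\qquad
 N=\lambda\int_{\{G>s_0\}}|H|^2G\log\frac g{s_0},\qquad
 W=\int_{\{G>s_0\}}g^\theta.
\]
Taking $w=\log_+(g/s_0)$ in \eqref{eq:green} gives
\begin{equation}\label{eq:QN}
 Q+N=\frac T\theta.
\end{equation}
The next lemma replaces the missing upper bound for the volume of ambient
balls.

\begin{lemma}\label{lem:volume}
With $\gamma=c_n^{1/(n-2)}/(n-2)$, we have $W\leq\gamma^2(Q+C)$.
\end{lemma}

\begin{proof}
The field $r\bar\nabla r$ has length $r$ and tangential divergence at least
$n$. Let $\phi\geq0$ be Lipschitz and vanish on $\partial D$. The first
variation formula gives
\begin{equation}\label{eq:variation}
 n\int_D\phi\leq\int_Dr\bigl(|\nabla\phi|^2+|H|^2\phi^2\bigr)^{1/2}.
\end{equation}
Here we used that $\nabla\phi$ and $H$ are orthogonal.

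Take $\phi=(g^\theta-s_0^\theta)_+$. By \eqref{eq:energy},
\[
 \int_D\phi=W-s_0^\theta\mu(s_0)\geq W-C.
\]
Lemma~\ref{lem:green} gives $r\leq(c_n/G)^{1/(n-2)}$. Also
$\theta-1/(n-2)=(\theta+1)/2$. So, on $\{G>s_0\}$, the last integrand in
\eqref{eq:variation} is at most
\[
 c_n^{1/(n-2)}g^{\theta/2}
 \Bigl(\theta^2\frac{|\nabla g|^2}G+|H|^2G\Bigr)^{1/2}.
\]
It vanishes almost everywhere outside this set. The Cauchy--Schwarz inequality
and $\lambda\int|H|^2G\leq1$ now give
\[
 W-C\leq\gamma W^{1/2}(Q+C)^{1/2}\leq\frac W2+\frac{\gamma^2}2(Q+C).\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:split}]
The identity in \eqref{eq:energy} with $s=1$ gives $\|X_y'\|_2\leq C$. For
$X_y''$, apply the Cauchy--Schwarz inequality on each set
$\{2^j<G\leq2^{j+1}\}$. Since $\theta>1$, \eqref{eq:energy} gives
\[
 \|X_y''\|_1\leq C\sum_{j\geq0}\mu(2^j)^{1/2}2^{j/2}
 \leq C\sum_{j\geq0}2^{j(1-\theta)/2}\leq C.
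\]

It remains to prove the first bound. We use the identity
$1-n'/2=n'/(2\theta)$. On the set where $G\leq s_0$, H\"older's inequality and
\eqref{eq:energy} give
\begin{equation}\label{eq:low}
 \int_{F\cap\{G\leq s_0\}}|X_y'|^{n'}\leq C|F|^{1-n'/2}s_0^{n'/2}\leq C.
\end{equation}

On the set where $G>s_0$, first consider the gradient. The definitions give
$\gamma^{2-n'}=\theta/\alpha_n$. By H\"older's inequality,
Lemma~\ref{lem:volume} and \eqref{eq:QN},
\begin{equation}\label{eq:gradient}
 \int_{\{G>s_0\}}|\nabla g|^{n'}\leq Q^{n'/2}W^{1-n'/2}
 \leq\gamma^{2-n'}(Q+C)
 \leq\frac T{\alpha_n}-\frac{\theta N}{\alpha_n}+C.
\end{equation}

For the mean curvature term, set $\ell=1+\log(g/s_0)$ on $\{G>s_0\}$. Then
\[
 \int_{\{G>s_0\}}|H|^2g\ell\leq\frac{1+N}\lambda.
\]
Divide the set into the regions $e^js_0<G\leq e^{j+1}s_0$ for $G\leq1$, and
the region $G>1$. The volume bound in \eqref{eq:energy} gives
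\[
 \int_{\{G>s_0\}}g^\theta\ell^{-\theta}
 \leq C+C\sum_{j\geq0}(1+j)^{-\theta}\leq C.
\]
By H\"older's inequality,
\begin{equation}\label{eq:curvature}
 \int_{\{G>s_0\}}(|H|g)^{n'}\leq C(1+N)^{n'/2}.
\end{equation}
Adding \eqref{eq:low}, \eqref{eq:gradient} and a constant multiple of
\eqref{eq:curvature}, we obtain
\[
 \int_F|X_y'|^{n'}\leq\frac T{\alpha_n}-\frac{\theta N}{\alpha_n}
 +C(1+N)^{n'/2}+C.
\]
Since $n\geq3$, we have $n'<2$. The negative term therefore absorbs the
curvature term, up to a constant. This proves \eqref{eq:split}.
\end{proof}

\section*{Disclosure of AI use}

This paper was prepared by an AI system.

\end{document}
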